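\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\phi{\varphi}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\CP}{\mathbb CP}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[A sharp Lagrangian isoperimetric inequality]%
{Hopf fibrations, holomorphic discs, and\\ a sharp isoperimetric
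inequality\\ for Lagrangian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Oh's volume minimisation problem for the Lagrangian sphere
in $\C^{n+1}\times\CP^n$ given by the graph of the Hopf fibration.
Suppose that all discs with boundary on a closed Lagrangian
submanifold $L$ have symplectic area a multiple of the area of a
projective line; this holds, for instance, if $L$ is simply
connected. We prove that the volume of $L$ is at least that of the
sphere, with equality only if $L$ is congruent to it. The case $n=0$
is the classical isoperimetric inequality. We also prove a sharp
volume bound for isotropic immersions. It gives Hamiltonian volume
minimising Lagrangian submanifolds which are not totally geodesic in
products of projective spaces, in every odd dimension.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the isoperimetric problem for Lagrangian
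submanifolds of products of K\"ahler manifolds.

A closed Lagrangian submanifold $L$ of a K\"ahler manifold is called
\emph{Hamiltonian volume minimising} if no Hamiltonian isotopy takes
it to a submanifold of smaller volume. The model example is a round
circle in~$\C$: Hamiltonian isotopies preserve the enclosed area, and
the minimising property is the isoperimetric inequality.
Oh~\cite{Oh90},~\cite{Oh93} posed the problem of finding such
submanifolds in higher dimensions.

Few answers are known outside calibrated geometry. Kleiner and
Oh~\cite{Oh90} proved that $\R P^n\subset\CP^n$ is minimising, by
combining a lower bound for Lagrangian intersections with a Crofton
formula. The same method applies to the product of equators in
$S^2\times S^2$~\cite{IOS} and to the real sphere in a complex
quadric~\cite{IST}. These submanifolds are totally geodesic. A recent
preprint of Luo, Ma and Yin~\cite{LMY} treats the Clifford torus
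in~$\CP^2$. All these proofs use the nonvanishing of Floer homology,
so they do not apply to a submanifold which, like the circle
in~$\C$, can be displaced from itself. For Lagrangian submanifolds
of~$\C^m$, Viterbo~\cite{Vi} bounded the volume from below in terms
of the displacement energy, without a sharp constant. The natural
candidates can fail: almost all product tori in $\C^m$ are not
minimising when $m\ge3$, see~\cite{Vi} and~\cite{IO}.

We consider $\C^{n+1}\times\CP^n$ with the product metric and the
symplectic form $\omega_0-\omega_{\FS}$, where a projective line has
area~$\pi$. (Complex conjugation in the second factor turns this form
into the usual sum.) The graph of the Hopf fibration,
\begin{equation}\label{sphere}
  \Sigma=\bigl\{(z,[z])\colon z\in\C^{n+1},\ |z|=1\bigr\},
\end{equation}
is a displaceable Lagrangian sphere of dimension $2n+1$,
see~\cite{ALP}. The topology of Lagrangian submanifolds of such
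products was studied in~\cite{BC} and~\cite{Bi}.

We prove that $\Sigma$ is Hamiltonian volume minimising, and that it
remains the minimiser in a much larger class. Call a Lagrangian
submanifold \emph{integral} if every disc with boundary on it has
symplectic area in~$\pi\Z$. This holds whenever its first integral
homology group vanishes. Theorem~\ref{main} states that every closed
integral Lagrangian submanifold $L\subset\C^{n+1}\times\CP^n$
satisfies
\[
  \vol(L)\ge\frac{(2\pi)^{n+1}}{n!}=\vol(\Sigma),
\]
with equality only if $L$ is congruent to~$\Sigma$. No assumption is
made on the topology or the isotopy class of~$L$. As far as we know,
$\Sigma$ is the first displaceable Lagrangian submanifold shown to be
Hamiltonian volume minimising which does not have a circle as a
factor.

The proof has two parts. The first is a sharp volume bound for
isotropic immersions in $\C^N\times Y$ and $\CP^N\times Y$, where $Y$
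is any closed K\"ahler manifold (Theorem~\ref{ineq}). The bound is in
terms of the symplectic area enclosed by a fibre of the projection
to~$Y$, which is a version of the Hopf invariant. The closest earlier
argument known to us is that of Goldstein~\cite{Go}, who bounded the
volume of isotropic submanifolds of $\CP^N$ by intersecting them with
complex subspaces. In the second part we use holomorphic discs to
show that the fibres of an \emph{embedded} integral Lagrangian
submanifold enclose nonzero area (Proposition~\ref{odd}).

The first part also gives minimisers in closed manifolds
(Section~\ref{examples}). Among them are Lagrangian spheres in
$\CP^{n+1}\times\CP^n$, for every product of Fubini--Study metrics in
which the second factor has the smaller lines. For the
K\"ahler--Einstein metric this sphere is minimal but not totally
geodesic. Our method needs the fibres to be curves. It does not
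decide Oh's conjecture on the Clifford tori of dimension at least
three.

\medskip

Our conventions are as follows:
\begin{itemize}
\item $\C^N$ has the standard Hermitian product
$\langle\,\cdot\,,\cdot\,\rangle$ and the symplectic form
$\omega_0=d\lambda$, where
$\lambda_z(\xi)=\frac12\im\langle\xi,z\rangle$;

\item $g_{\FS}$ is the metric on $\CP^N$ for which the Hopf map from
the unit sphere is a Riemannian submersion, and $\omega_{\FS}$ is its
K\"ahler form, so that $\vol(\CP^N)=\pi^N/N!$;

\item $P$ denotes either $\C^N$ or $\CP^N$, with K\"ahler
form~$\omega_P$;

\item $(Y,g_Y,\omega_Y)$ is a closed connected K\"ahler manifold of
complex dimension $n\ge1$;

\item $P\times Y$ has the product metric and the symplectic form
$\omega=\omega_P-\omega_Y$.
\end{itemize}

\section{Circle bundles on quadrics}\label{bundles}
We begin with the submanifolds for which our inequalities will be
equalities. Each of them is a circle bundle over~$Y$ whose projection
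to $P$ lies on a Hermitian quadric.

\begin{construction}\label{constr}\

(a) Let $r>0$, and let $\phi\colon Y\to\CP^{N-1}$ be a holomorphic
map with $g_Y=r^2\phi^*g_{\FS}$. We set
\[
  \cZ=\bigl\{(z,y)\in\C^N\times Y\colon z\in\phi(y),\ |z|=r\bigr\}.
\]

(b) Let $0<s<1$, let $\C^{N+1}=U\oplus V$ be an orthogonal splitting,
and let $\phi\colon Y\to\mathbb P(U)$ and
$\psi\colon Y\to\mathbb P(V)$ be holomorphic maps with
\begin{equation}\label{metric}
  g_Y=(1-s)\,\phi^*g_{\FS}+s\,\psi^*g_{\FS}.
\end{equation}
We define $\cZ\subset\CP^N\times Y$ by
\[
  \cZ=\bigl\{([u+v],y)\colon u\in\phi(y),\ v\in\psi(y),\
  |u|^2=1-s,\ |v|^2=s\bigr\}.
\]
\end{construction}

The sphere~\eqref{sphere} is case~(a) with $Y=\CP^n$,
$\phi=\mathrm{id}$ and $r=1$. Recall that a map to $P\times Y$ is
\emph{isotropic} if it pulls $\omega$ back to zero.

\begin{proposition}\label{model}
The submanifold $\cZ$ is isotropic of dimension $2n+1$, and
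\[
  \vol(\cZ)=2^n\,\ell\,\vol(Y),
\]
where $\ell=2\pi r$ in case~{\rm(a)} and $\ell=2\pi\sqrt{s(1-s)}$ in
case~{\rm(b)}.
\end{proposition}
\begin{proof}
The fibres of $\cZ\to Y$ are circles of length~$\ell$. In case~(b),
fix a point $([u+v],y)$ of~$\cZ$. Extend $u$ and $v$ to local lifts
of $\phi$ and $\psi$ of constant norm, such that $du$ is Hermitian
orthogonal to $u$ and $dv$ to~$v$ at~$y$. Then $A=du+dv$ is a complex
linear map from $T_yY$ to the orthogonal complement of $u$ and~$v$,
and it is isometric by~\eqref{metric}. In case~(a) we take $A=dz$ for
a similar lift $z$ of~$\phi$.

In both cases the tangent space of $\cZ$ is the sum of the graph of
$A$ and the tangent line of the fibre. These summands are orthogonal
both for the metric and for~$\omega$. The graph of $A$ is isotropic,
and the metric on it is~$2g_Y$. Both statements follow.
\end{proof}

\section{Isotropic immersions}\label{immersions}
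Let $\gamma$ be a smooth map from a closed oriented 1-manifold,
possibly disconnected, to~$P$. Its \emph{area} $a(\gamma)$ is the
integral of $\omega_P$ over a 2-chain with boundary~$\gamma$. This is
a real number if $P=\C^N$ and an element of $\R/\pi\Z$ if $P=\CP^N$.
We put
\[
  \ell(a)=\begin{cases}
  2\sqrt{\pi|a|}&\text{if }P=\C^N,\\
  2\sqrt{a(\pi-a)}&\text{if }P=\CP^N\text{ and }0\le a<\pi.
  \end{cases}
\]
The following lemma is known; for the projective case
see~\cite{Mo}. We give the proof by Hurwitz's method of Fourier
series, which is also used for $a=\pi/3$ in~\cite[\S2]{LMY}.

\begin{lemma}\label{loops}
We have $\len(\gamma)\ge\ell(a(\gamma))$. Suppose that equality holds
and $\gamma$ is an immersion of a nonempty manifold. Then $\gamma$ is
a diffeomorphism onto a single circle of the following form.
\begin{itemize}
\item[(a)] If $P=\C^N$, the circle is $\{c+e^{i\theta}v\}$ with
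$\pi|v|^2=|a(\gamma)|$.
\item[(b)] If $P=\CP^N$ and $a(\gamma)=\pi s$ with $0\le s<1$, the
circle is $\{[u+e^{i\theta}v]\}$, oriented by~$\theta$, with
$\langle u,v\rangle=0$, $|u|^2=1-s$ and $|v|^2=s>0$.
\end{itemize}
\end{lemma}
\begin{proof}
First let $\gamma$ be a single loop, parametrised by $[0,2\pi]$ with
constant speed. If $P=\C^N$, we write $\gamma=\sum c_ke^{ikt}$. Then
\[
  \len(\gamma)^2=4\pi^2\sum k^2|c_k|^2,\qquad
  a(\gamma)=\pi\sum k|c_k|^2.
\]
This gives the inequality. In the case of equality only $c_0$ and one
of $c_1,c_{-1}$ can be nonzero.

If $P=\CP^N$, let $Z$ be a horizontal lift of $\gamma$ to the unit
sphere. By Stokes' theorem, $Z(2\pi)=e^{-2\pi is}Z(0)$, so that
$Z=\sum c_ke^{i(k-s)t}$. Integrating the equations $|Z|^2=1$ and
$\langle Z',Z\rangle=0$, we get $\sum|c_k|^2=1$ and
$\sum k|c_k|^2=s$. Therefore
\[
  \frac{\len(\gamma)^2}{4\pi^2}=\sum(k-s)^2|c_k|^2
  =s(1-s)+\sum k(k-1)|c_k|^2\ge s(1-s).
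\]
In the case of equality only $u=c_0$ and $v=c_1$ can be nonzero, and
they are orthogonal because $|Z|$ is constant.

The function $\ell^2$ is subadditive. This is clear for~$\C^N$.
For~$\CP^N$ and $a,b\in[0,\pi)$, the difference
$\ell(a)^2+\ell(b)^2-\ell(a+b)^2$ equals $8ab$ or
$8(\pi-a)(\pi-b)$. Hence, if $\gamma$ has components~$\gamma_j$, then
\[
  \len(\gamma)^2\ge\sum\len(\gamma_j)^2\ge\sum\ell(a(\gamma_j))^2
  \ge\ell(a(\gamma))^2.
\]
The first inequality is strict if two components have positive
length.
\end{proof}

For the rest of this section $L$ is a closed manifold of dimension
$2n+1$, and
\[
  F=(f,p)\colon L\looparrowright P\times Y
\]
is an isotropic immersion. Thus $f^*\omega_P=p^*\omega_Y$. We give
$L$ the induced metric and denote its volume by~$\vol(F)$. For a
regular value $y$ of~$p$, we denote by $\gamma_y$ the restriction of
$f$ to the closed 1-manifold~$p^{-1}(y)$. It is an immersion, and its
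length is the length of $p^{-1}(y)$ in~$L$.

Let $x$ be a regular point of~$p$, and let $H_x\subset T_xL$ be the
orthogonal complement of $\ker dp$. Then $dF(H_x)$ is the graph of a
real linear map
\[
  A_x\colon T_{p(x)}Y\to T_{f(x)}P.
\]
The image of $A_x$ is orthogonal to $df(\ker dp)$ for the Riemannian
metric of~$P$.

\begin{lemma}\label{coarea}
We have
\[
  \vol(F)\ge2^n\int_Y\len(\gamma_y)\,d\!\vol(y).
\]
If equality holds, then $p$ is a submersion and every $A_x$ is a
complex linear isometric embedding.
\end{lemma}
\begin{proof}
By the coarea formula, the integral equals $\int_L\Jac p$, where
$\Jac p$ is the continuous function $\det(dp\,dp^T)^{1/2}$. It
vanishes at the critical points of~$p$. At a regular point, let
$\sigma_1,\ldots,\sigma_{2n}$ be the singular values of $A=A_x$.
Since $F$ is isotropic, $A^*\omega_P=\omega_Y$. Wirtinger's
inequality for the form $\omega_P^n/n!$ then gives
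$\prod\sigma_j\ge1$. Therefore
\[
  (\Jac p)^{-1}=\prod_{j=1}^{2n}(1+\sigma_j^2)^{1/2}
  \ge2^n\prod_{j=1}^{2n}\sigma_j^{1/2}\ge2^n.
\]
This proves the inequality.

If equality holds, then $\Jac p=2^{-n}$ everywhere. So $p$ is a
submersion and all $\sigma_j$ are equal to~1, that is, $A$ is
isometric. The inner product of $iAX$ and $A(iX)$ is
$\omega_P(AX,A(iX))=|X|^2$, and both vectors have length~$|X|$. Hence
they coincide.
\end{proof}

A smooth family of isotropic immersions $F_t$, $0\le t\le1$, is a map
$[0,1]\times L\to P\times Y$ which pulls $\omega$ back to
$dt\wedge\alpha_t$, where the $\alpha_t$ are closed 1-forms on~$L$.
The family is an \emph{exact deformation} if all $\alpha_t$ are
exact. Hamiltonian isotopies give exact deformations. If
$H^1(L;\R)=0$, then every family of isotropic immersions is exact.

\begin{lemma}\label{invariant}
Assume that $L$ is oriented, and orient the regular fibres of $p$
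accordingly. Then $a(F)=a(\gamma_y)$ does not depend on the regular
value~$y$, and it is preserved by exact deformations.
\end{lemma}
\begin{proof}
Join two regular values $y_0,y_1$ by a path $\delta$ transverse
to~$p$. The set $S=\{(t,x)\colon p(x)=\delta(t)\}$ is a compact
oriented surface with boundary $p^{-1}(y_1)-p^{-1}(y_0)$. Since $p$
has rank at most one on~$S$,
\[
  a(\gamma_{y_1})-a(\gamma_{y_0})=\int_Sf^*\omega_P
  =\int_Sp^*\omega_Y=0.
\]

Now let $F_t=(f_t,p_t)$ be an exact deformation, with
$\alpha_t=dh_t$ for a smooth function $h$ on $[0,1]\times L$. By
Sard's theorem, there is a common regular value $y$ of $p_0$, $p_1$
and the map $(t,x)\mapsto p_t(x)$. Its preimage
$S\subset[0,1]\times L$ is a compact oriented surface with boundary
$p_1^{-1}(y)-p_0^{-1}(y)$. The pullback of $\omega_Y$ to $S$ is zero.
Hence
\[
  a(F_1)-a(F_0)=\int_Sdt\wedge dh=-\int_{\partial S}h\,dt=0.\qedhere
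\]
\end{proof}

The next lemma describes the case of equality.

\begin{lemma}\label{rigid}
Assume that equality holds in Lemma~\ref{coarea}.
\begin{itemize}
\item[(a)] Let $P=\C^N$, and suppose that every $\gamma_y$ is a
diffeomorphism onto a circle as in Lemma~\ref{loops}\,{\rm(a)}, with
$|v|=r$ independent of~$y$. Then $F$ is an embedding, and its image is
a translate of a submanifold from
Construction~\ref{constr}\,{\rm(a)}.
\item[(b)] Let $P=\CP^N$ and let $L$ be oriented. Suppose that every
$\gamma_y$ is a diffeomorphism onto an oriented circle as in
Lemma~\ref{loops}\,{\rm(b)}, with $s$ independent of~$y$. Then $F$ is
an embedding, and its image is a submanifold from
Construction~\ref{constr}\,{\rm(b)}.
\end{itemize}
\end{lemma}
\begin{proof}
In both cases $F$ is injective, hence an embedding, and $p$ is a
circle bundle.

(a) The centre $c(y)$ of the circle $\gamma_y$ is a smooth function
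on~$Y$. A local section of $p$ gives a smooth local choice of $v(y)$,
and $F(L)$ is parametrised by $(c(y)+e^{i\theta}v(y),y)$. At this
point the map $A_x$ has the form
\[
  A_\theta X=dc(X)+e^{i\theta}dv(X)+i\tau e^{i\theta}v,
  \qquad\tau=\tau(\theta,X)\in\R.
\]
Its image is a complex subspace orthogonal to the tangent vector
$ie^{i\theta}v$ of the circle. It is therefore Hermitian orthogonal
to~$v$. Since $|v|$ is constant, we get
\[
  0=\re\langle A_\theta X,e^{i\theta}v\rangle
  =\re\bigl(e^{-i\theta}\langle dc(X),v\rangle\bigr)
\]
for all~$\theta$. Thus $\langle dc(X),v\rangle=0$ and
$A_\theta=dc+e^{i\theta}(dv)^\perp$, where $\perp$ denotes the
component Hermitian orthogonal to~$v$.

As $A_\theta$ is complex linear for all~$\theta$, so are $dc$ and
$(dv)^\perp$. Hence $c\colon Y\to\C^N$ is holomorphic, and therefore
constant. The globally defined map $\phi=[v]$ is also holomorphic.
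Finally, $g_Y=r^2\phi^*g_{\FS}$ because $A_\theta$ is isometric.

(b) Choose a local section of $p$ and a unit lift of its image
under~$f$. Using them as initial points, we obtain $u(y)$ and $v(y)$
as the Fourier coefficients in the proof of Lemma~\ref{loops}. So $u$
and $v$ are smooth, and the lines $\phi=[u]$ and $\psi=[v]$ do not
depend on the choices. We identify the tangent space of $\CP^N$ at
$[u+e^{i\theta}v]$ with the orthogonal complement of
$u+e^{i\theta}v$. Then
\[
  A_\theta X=du(X)+e^{i\theta}dv(X)+i\tau_1u+i\tau_2e^{i\theta}v,
  \qquad\tau_1,\tau_2\in\R.
\]
As before, this vector is Hermitian orthogonal to the tangent vector
of the circle, and hence to both $u$ and~$v$. The equation
$\re\langle A_\theta X,u\rangle=0$ for all $\theta$ gives
$\langle dv(X),u\rangle=0$. Differentiating $\langle u,v\rangle=0$,
we also get $\langle du(X),v\rangle=0$. It follows that
$A_\theta=(du)^\perp+e^{i\theta}(dv)^\perp$, where $(du)^\perp$ and
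$(dv)^\perp$ are the components orthogonal to $u$ and to~$v$,
respectively. Both are complex linear, so $\phi$ and $\psi$ are
holomorphic. Averaging $|A_\theta X|^2=|X|^2$ over $\theta$
gives~\eqref{metric}.

It remains to find the splitting $U\oplus V$. Let $\hat u,\hat v$ be
holomorphic lifts of $\phi,\psi$ over a coordinate ball. The function
$\langle\hat u(y),\hat v(y')\rangle$ is holomorphic in~$y$,
antiholomorphic in~$y'$, and zero for $y=y'$. So it vanishes
identically. By analytic continuation, the linear spans of $\phi(Y)$
and $\psi(Y)$ are orthogonal.
\end{proof}

\begin{theorem}\label{ineq}
Let $F\colon L\looparrowright P\times Y$ be an isotropic immersion of
a closed oriented manifold of dimension $2n+1$. Then
\[
  \vol(F)\ge2^n\,\ell(a(F))\,\vol(Y),
\]
and the right-hand side is preserved by exact deformations. Equality
holds if and only if $F$ is an embedding onto a submanifold from
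Construction~\ref{constr}, up to a translation if $P=\C^N$. In
particular, each of these submanifolds minimises volume under exact
deformations.
\end{theorem}
\begin{proof}
The inequality and the invariance follow from Lemmas~\ref{loops},
\ref{coarea} and~\ref{invariant}. The fibres of $\cZ$ have area
$\pm\pi r^2$ or $\pm\pi s$, so equality holds for $\cZ$ by
Proposition~\ref{model}.

Conversely, assume equality. Then $a(F)\ne0$, and equality holds in
Lemma~\ref{coarea}. Moreover, $\len(\gamma_y)=\ell(a(F))$ for almost
all~$y$. Since $p$ is a submersion, this length is continuous in~$y$,
so the same holds for all~$y$. Now we apply Lemmas~\ref{loops}
and~\ref{rigid}.
\end{proof}

\section{Lagrangian embeddings and holomorphic discs}\label{embeddings}
In this section $W=\C^{n+1}\times\CP^n$, and $f$ and $p$ denote the
projections of a submanifold $L\subset W$ to the two factors.
Theorem~\ref{ineq} already shows that $\Sigma$ is Hamiltonian volume
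minimising. We now remove the assumption that $L$ is a deformation
of~$\Sigma$.

Recall that $L$ is integral if $\omega$ takes values in $\pi\Z$ on
$\pi_2(W,L)$. If $H_1(L;\Z)=0$, then $H_2(W;\Z)\to H_2(W,L;\Z)$ is
onto, so $L$ is integral.

\begin{theorem}\label{main}
Let $L\subset\C^{n+1}\times\CP^n$ be a closed connected integral
Lagrangian submanifold, orientable or not. Then
\[
  \vol(L)\ge\frac{(2\pi)^{n+1}}{n!}.
\]
Equality holds if and only if $L$ is the image of the
sphere~\eqref{sphere} under a unitary transformation and a
translation of~$\C^{n+1}$.
\end{theorem}

\begin{remark}
Small Lagrangian tori show that integrality cannot be dropped. Small
Whitney spheres in a Darboux chart show that the statement fails for
immersions, even of simply connected manifolds.
\end{remark}

The theorem will be deduced from the following fact.

\begin{proposition}\label{odd}
Let $L$ be as in Theorem~\ref{main}. For every regular value $y$
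of~$p$, the curve $\gamma_y$ has a component whose area is an odd
multiple of~$\pi$.
\end{proposition}

To prove it we lift $L$ to a quadric in a vector space.

\begin{construction}\label{lift}
Let $(z,w)$ be the coordinates in
$\C^{2n+2}=\C^{n+1}\times\C^{n+1}$. The map
$(z,w)\mapsto(z,[\bar w])$ from the quadric $|w|=1$ to $W$ is the
quotient by the free circle action $(z,w)\mapsto(z,e^{i\theta}w)$. It
pulls $\omega$ back to~$\omega_0$. Hence
\[
  \Gamma=\bigl\{(z,w)\colon|w|=1,\ (z,[\bar w])\in L\bigr\}
\]
is a closed connected Lagrangian submanifold of $\C^{2n+2}$, and a
principal circle bundle over~$L$.
\end{construction}

Lifts of this kind are used in~\cite{BC} and~\cite{Bi} to study the
topology of Lagrangian submanifolds. For $L=\Sigma$ we obtain the
Hamiltonian-minimal submanifold associated with one real quadric by
Mironov~\cite{Mi}; see Mironov and Panov~\cite[\S5]{MP}.

The form $\lambda$ is closed on~$\Gamma$, and its integral over an
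orbit is~$\pi$. All its periods lie in~$\pi\Z$. Indeed, the
projection of a loop in $\Gamma$ bounds a disc in~$W$. This disc
lifts to the quadric, and the boundary of the lift differs from the
loop by a multiple of an orbit in $H_1(\Gamma;\Z)$. So the period is
congruent modulo $\pi$ to the area of the disc.

It follows that $2\lambda|_\Gamma=d\vartheta$ for a map
$\vartheta\colon\Gamma\to\R/2\pi\Z$ with
$\vartheta(z,e^{i\theta}w)=\vartheta(z,w)+\theta$. The level set
$\vartheta=0$ is a section of $\Gamma\to L$. We write this section as
$(f,q)$, with $q\colon L\to S^{2n+1}$. Then
\begin{equation}\label{section}
  \Gamma=\bigl\{(f(x),e^{i\theta}q(x))\bigr\}\cong S^1\times L,
  \qquad p=[\bar q],\qquad f^*\lambda+q^*\lambda=0.
\end{equation}
We shall show that $q$ has odd degree.

Let $D\subset\C$ be the closed unit disc and $G$ its group of
conformal automorphisms. Fix a point $b_0=(z_0,w_0)\in\Gamma$. The
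orbit through $b_0$ bounds the disc
\[
  u_0(\zeta)=(z_0,\zeta w_0).
\]
Along its boundary the tangent planes of $\Gamma$ are
\begin{equation}\label{planes}
  (1\oplus e^{i\theta})\Lambda,\qquad\Lambda=T_{b_0}\Gamma.
\end{equation}
Thus the class $[u_0]\in H_2(\C^{2n+2},\Gamma;\Z)$ has Maslov index
$2n+2$. Its area is~$\pi$, the least positive area of a relative
class.

Fix an open ball containing~$\Gamma$. Let $\mathcal J$ be the space
of $\omega_0$-compatible almost complex structures which agree with
the standard structure $J_0$ outside this ball, with the $C^\infty$
topology. For $J\in\mathcal J$, let $\cM(J)$ be the set of
$J$-holomorphic maps $(D,\partial D)\to(\C^{2n+2},\Gamma)$ in the
class~$[u_0]$. We use two standard facts about classes of least
positive area.
\begin{itemize}
\item[(i)] If $J_k\to J$ in $\mathcal J$ and $u_k\in\cM(J_k)$, then
there are $g_k\in G$ such that a subsequence of $u_k\circ g_k$
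converges in $C^\infty$ to an element of~$\cM(J)$.

\item[(ii)] For a dense set of $J\in\mathcal J$, the linearised
Cauchy--Riemann operator is onto at every element of~$\cM(J)$. Then
$\cM(J)$ is a smooth manifold of dimension
$\dim\Gamma+2n+2=4n+4$, and $G$ acts on it freely and properly.
\end{itemize}
Fact~(i) is Gromov compactness~\cite{Fr}: the discs stay in the
closure of the ball by the maximum principle, there are no
holomorphic spheres, and the area $\pi$ cannot be shared between two
nonconstant discs. For~(ii), a disc of least positive area is simple
by Lazzarini's decomposition theorem~\cite{La}, and simple discs are
regular for generic~$J$; see~\cite[\S3]{BCo}.

For $J\in\mathcal J$ and $b\in\Gamma$ we consider the problem
\begin{equation}\label{problem}
  u\in\cM(J),\qquad u(1)=b,\qquad w(u(0))=0.
\end{equation}
A solution is \emph{nondegenerate} if the linearisation of the whole
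system, including the two point conditions, is invertible. Discs
swept out by a complexified circle action, such as~$u_0$, are also
counted in other contexts, see for example~\cite{EL}.

\begin{lemma}\label{unique}
If $(J,b)$ is sufficiently close to $(J_0,b_0)$,
then~\eqref{problem} has exactly one solution, and this solution is
nondegenerate.
\end{lemma}
\begin{proof}
Let $u=(z,w)$ be a solution for $(J_0,b_0)$. Then
$w(\zeta)=\sum_{k\ge1}c_k\zeta^k$, and $\sum|c_k|^2=1$ because
$|w|=1$ on~$\partial D$. The area of $w$ is
$\pi\sum k|c_k|^2\ge\pi$, while the areas of the holomorphic maps $z$
and $w$ add up to~$\pi$. Hence $z$ is constant and $w$ is linear,
that is, $u=u_0$.

The linearised problem at $u_0$ is Fredholm of index
\[
  (4n+4)-(2n+2)-(2n+2)=0.
\]
An element of its kernel is a holomorphic map $\xi=(\xi_1,\xi_2)$
with boundary values in the planes~\eqref{planes}, such that
$\xi(1)=0$ and $\xi_2(0)=0$. The map $(\xi_1,\xi_2/\zeta)$ is then
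holomorphic on $D$ and takes $\partial D$ into the fixed Lagrangian
plane~$\Lambda$. It has zero area by Stokes' theorem, so it is
constant. Since $\xi(1)=0$, we get $\xi=0$. Thus $u_0$ is
nondegenerate. By the implicit function theorem, for $(J,b)$ near
$(J_0,b_0)$ there is exactly one solution near~$u_0$, and it is
nondegenerate.

To exclude other solutions, let $u_k$ solve~\eqref{problem} for
$(J_k,b_k)\to(J_0,b_0)$. By~(i), after passing to a subsequence we
have $u_k\circ g_k\to u_\infty\in\cM(J_0)$ and
$g_k^{-1}(0)\to\zeta_\infty\in D$. Since
$w(u_\infty(\zeta_\infty))=0$, the point $\zeta_\infty$ is not
on~$\partial D$. So the $g_k$ stay in a compact subset of~$G$, and a
subsequence of $u_k$ itself converges. The limit is a solution for
$(J_0,b_0)$, hence equal to~$u_0$. Therefore all solutions lie near
$u_0$ when $(J,b)$ is close enough to $(J_0,b_0)$.
\end{proof}

\begin{lemma}\label{degree}
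The map $q\colon L\to S^{2n+1}$ has nonzero degree modulo~$2$.
\end{lemma}
\begin{proof}
Choose $J$ as in~(ii), and a regular value $b$ of the map
$\cM(J)\to\Gamma$, $u\mapsto u(1)$, so that Lemma~\ref{unique}
applies to~$(J,b)$. The preimage $\cM_b$ of $b$ is a manifold of
dimension $2n+2$. Let $G_1\subset G$ be the stabiliser of
$1\in\partial D$. It is two-dimensional and acts simply transitively
on the interior of~$D$.

The quotient $\cM(J)/G$ is compact by~(i), and $\cM(J)/G_1$ is a
circle bundle over it. Hence $\cM_b/G_1$ is a closed manifold of
dimension~$2n$, and the associated disc bundle
\[
  E=\cM_b\times_{G_1}D
\]
is a compact manifold of dimension $2n+2$ with boundary. The
evaluation map $e[u,\zeta]=u(\zeta)$ takes $\partial E$ to~$\Gamma$,
so we have a map of pairs
\[
  w\circ e\colon(E,\partial E)\to(\C^{n+1},S^{2n+1}).
\]
The interior of $E$ is identified with $\cM_b$ by $u\mapsto[u,0]$.
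Under this identification the zeros of $w\circ e$ are the solutions
of~\eqref{problem}. By Lemma~\ref{unique}, there is exactly one zero,
and it is nondegenerate. Removing a small ball around it and
projecting radially, we see that
$w\circ e\colon\partial E\to S^{2n+1}$ has nonzero degree modulo~2.

By~\eqref{section}, this map is the composite
\[
  \partial E\xrightarrow{\ e\ }S^1\times L
  \xrightarrow{\ \mathrm{id}\times q\ }S^1\times S^{2n+1}
  \longrightarrow S^{2n+1},
\]
where the last arrow is scalar multiplication. Since $n\ge1$, the
K\"unneth formula shows that the last arrow induces the same map on
$H^{2n+1}(\,\cdot\,;\Z/2)$ as the projection to the second factor. If
$q$ induced zero on this group, then so would the composite, which is
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{odd}]
Let $O=\{w\in S^{2n+1}\colon[\bar w]=y\}$. Since $y$ is a regular
value of $p=[\bar q]$, the map $q$ is transverse to the circle~$O$,
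and $q^{-1}(O)=p^{-1}(y)$. A regular value of the restriction
$q\colon p^{-1}(y)\to O$ is therefore a regular value of~$q$. It has
an odd number of preimages by Lemma~\ref{degree}. So some component
$C$ of $p^{-1}(y)$ is mapped to $O$ with odd degree~$d$.
By~\eqref{section}, the area of $f|_C$ is
\[
  \int_Cf^*\lambda=-\int_Cq^*\lambda=-\pi d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{odd} and Lemma~\ref{loops}, every regular fibre
of $p$ has a component of length at least~$2\pi$. Lemma~\ref{coarea}
gives
\[
  \vol(L)\ge2^n\cdot2\pi\cdot\frac{\pi^n}{n!}
  =\frac{(2\pi)^{n+1}}{n!}.
\]
This number is the volume of $\Sigma$ by Proposition~\ref{model}.

Assume that equality holds. Then equality holds in
Lemma~\ref{coarea}, so $p$ is a submersion, and all its fibres have
length~$2\pi$. Each fibre therefore consists only of the component
given by Proposition~\ref{odd}. By Lemma~\ref{loops}, it is mapped
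diffeomorphically onto a unit circle in a complex affine line. By
Lemma~\ref{rigid}\,(a), a translate of $L$ is given by
Construction~\ref{constr}\,(a) for $r=1$ and a holomorphic local
isometry $\phi\colon\CP^n\to\CP^n$. Such a map is a covering, hence a
holomorphic isometry, and so it is induced by a unitary
transformation~$T$. The translate of $L$ is then
$\{(Tz,[z])\colon|z|=1\}$.
\end{proof}

\section{Examples of volume minimising Lagrangian submanifolds}\label{examples}
The isotropic submanifolds of Section~\ref{bundles} become Lagrangian
when $P$ is replaced by a complex submanifold of the right dimension.

\begin{proposition}\label{lagr}
Let $\cZ\subset P\times Y$ be given by Construction~\ref{constr}, and
let $M\subset P$ be a complex submanifold of dimension $n+1$ such
that $\cZ\subset M\times Y$. Then $\cZ$ is a Hamiltonian volume
minimising Lagrangian submanifold of $M\times Y$. If
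$H^1(\cZ;\R)=0$, then it minimises volume under all deformations
through Lagrangian immersions.
\end{proposition}
\begin{proof}
The submanifold $\cZ$ is isotropic of half the dimension of
$M\times Y$. The deformations in question are exact deformations in
$P\times Y$, so Theorem~\ref{ineq} applies.
\end{proof}

\begin{example}[two projective spaces]
Let $M=\CP^{n+1}$, and let $Y=\CP^n$ with the metric $s\,g_{\FS}$,
where $0<s<1$. Taking $\phi$ constant and $\psi=\mathrm{id}$, we
obtain the Lagrangian sphere
\[
  \Sigma_s=\bigl\{\bigl([\sqrt{1-s}:\sqrt s\,z],[z]\bigr)\colon
  z\in S^{2n+1}\bigr\}\subset\CP^{n+1}\times\CP^n.
\]
It minimises volume under all Lagrangian deformations, and
\[
  \vol(\Sigma_s)=\frac{(2\pi)^{n+1}}{n!}\,s^n\sqrt{s(1-s)}.
\]

The minimiser is unique up to unitary transformations of the first
factor. Indeed, by the proof of Theorem~\ref{ineq}, any minimiser is
given by some $\phi,\psi$ satisfying~\eqref{metric} with the
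same~$s$. The image of a nonconstant holomorphic map from $\CP^n$ has
dimension~$n$, and $\dim U+\dim V=n+2<2n+2$. So one of $\phi,\psi$ is
constant. The other is a holomorphic local homothety of~$\CP^n$,
hence an isometry. If $\phi$ is constant, we recover~$\Sigma_s$. If
$\psi$ is constant, then $s=\frac12$ by~\eqref{metric}, and we
recover $\Sigma_s$ by exchanging $U$ and~$V$.

The fibres of $\Sigma_s\to\CP^n$ are orbits of a Killing field of
constant length, so they are geodesics of~$\Sigma_s$. They are
geodesics of $\CP^{n+1}$ only for $s=\frac12$. Thus $\Sigma_s$ is not
totally geodesic for $s\ne\frac12$. For $s=\frac{n+1}{n+2}$ the
ambient metric is K\"ahler--Einstein. The mean curvature form of a
Hamiltonian-minimal submanifold is then harmonic~\cite{Oh93}, so it
vanishes on a sphere, and $\Sigma_s$ is minimal.
\end{example}

\begin{example}[three projective spaces]
Let $M=\CP^{k+l+1}$ and $Y=\CP^k\times\CP^l$, and let $\phi,\psi$ be
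the two projections. For each $0<s<1$ we give $Y$ the
metric~\eqref{metric}. We obtain a Hamiltonian volume minimising
Lagrangian submanifold
\[
  (S^{2k+1}\times S^{2l+1})/S^1\subset
  \CP^{k+l+1}\times\CP^k\times\CP^l.
\]
\end{example}

\begin{example}[Grassmannians and quadrics]
Let $m\ge2$ and $1\le k\le m$. Let $M$ be the Grassmannian of
$k$-planes in $\C^m\oplus\C e$, embedded by the Pl\"ucker map, with
$U=\Lambda^k\C^m$ and $V=\Lambda^{k-1}\C^m\wedge e$. Let $Y$ be the
manifold of flags $E'\subset E\subset\C^m$ with $\dim E'=k-1$ and
$\dim E=k$. We put $\phi=\Lambda^kE$ and
$\psi=\Lambda^{k-1}E'\wedge e$. A sum of vectors from these two lines
is decomposable, and $\dim Y=\dim M-1$. Hence Proposition~\ref{lagr}
applies for each of the metrics~\eqref{metric}. The same is true for
the quadric $M=\{\sum u_jv_j=0\}\subset\CP^{2k+1}$, where $Y$ is the
hypersurface with the same equation in $\CP^k\times\CP^k$.
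\end{example}

\begin{example}[arbitrary projective base]
Let $Y$ be a projective manifold and $\mathcal L$ a holomorphic line
bundle on it. Write $\mathcal L$ as a quotient of two very ample
bundles, let $\phi$ and $\psi$ be the corresponding embeddings, and
define $g_Y$ by~\eqref{metric}. The projective lines joining
$\phi(y)$ to $\psi(y)$ sweep out a smooth scroll
$M\subset\mathbb P(U\oplus V)$ of dimension $n+1$. By
Proposition~\ref{lagr}, the unit circle bundle of $\mathcal L$ is a
Hamiltonian volume minimising Lagrangian submanifold of the closed
K\"ahler manifold $M\times Y$.
\end{example}

\begin{example}[one real quadric]
Theorem~\ref{main} has an equivalent form in Euclidean space. Let
$\Gamma\subset\C^{2n+2}$ be a closed connected Lagrangian submanifold
which lies on the quadric $|w|=1$, and assume that the periods of
$\lambda$ on $\Gamma$ are in~$\pi\Z$. Being Lagrangian, $\Gamma$ is a
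union of characteristic circles of the quadric. It therefore arises
from an integral Lagrangian submanifold $L$ by
Construction~\ref{lift}, and $\vol(\Gamma)=2\pi\vol(L)$. We conclude
that
\[
  \vol(\Gamma)\ge\frac{(2\pi)^{n+2}}{n!}.
\]
Equality holds only if $\Gamma$ is congruent to
$\{e^{i\theta}(z,\bar z)\colon|z|=1\}\cong S^1\times S^{2n+1}$. This
is the submanifold of~\cite{Mi} and~\cite{MP} obtained by rotating a
round sphere in a Lagrangian plane.
\end{example}

\begin{thebibliography}{99}

\bibitem{ALP} M.~Audin, F.~Lalonde and L.~Polterovich.
\emph{Symplectic rigidity: Lagrangian submanifolds}. In: Holomorphic
Curves in Symplectic Geometry, Progr. Math.~117, Birkh\"auser, Basel,
1994, 271--321.

\bibitem{Bi} P.~Biran. \emph{Lagrangian non-intersections}. Geom.
Funct. Anal.~16 (2006), 279--326.

\bibitem{BC} P.~Biran and K.~Cieliebak. \emph{Symplectic topology on
subcritical manifolds}. Comment. Math. Helv.~76 (2001), 712--753.

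\bibitem{BCo} P.~Biran and O.~Cornea. \emph{Quantum structures for
Lagrangian submanifolds}. Preprint, arXiv:0708.4221.

\bibitem{EL} J.~D.~Evans and Y.~Lekili. \emph{Floer cohomology of the
Chiang Lagrangian}. Selecta Math.~21 (2015), 1361--1404.

\bibitem{Fr} U.~Frauenfelder. \emph{Gromov convergence of
pseudoholomorphic disks}. J.~Fixed Point Theory Appl.~3 (2008),
215--271.

\bibitem{Go} E.~Goldstein. \emph{Volume minimization and estimates
for certain isotropic submanifolds in complex projective spaces}.
Asian J. Math.~9 (2005).

\bibitem{IO} H.~Iriyeh and H.~Ono. \emph{Almost all Lagrangian torus
orbits in $\CP^n$ are not Hamiltonian volume minimizing}.
arXiv:1512.01940.

\bibitem{IOS} H.~Iriyeh, H.~Ono and T.~Sakai. \emph{Integral geometry
and Hamiltonian volume minimizing property of a totally geodesic
Lagrangian torus in $S^2\times S^2$}. Proc. Japan Acad. Ser.~A~79
(2003), 167--170.

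\bibitem{IST} H.~Iriyeh, T.~Sakai and H.~Tasaki. \emph{Lagrangian
Floer homology of a pair of real forms in Hermitian symmetric spaces
of compact type}. J.~Math. Soc. Japan~65 (2013), 1135--1151.

\bibitem{La} L.~Lazzarini. \emph{Relative frames on $J$-holomorphic
curves}. J.~Fixed Point Theory Appl.~9 (2011), 213--256.

\bibitem{LMY} Y.~Luo, H.~Ma and J.~Yin. \emph{Oh's volume
minimization conjecture for the Clifford torus in $\mathbb{CP}^2$}.
Preprint, arXiv:2612.24946.

\bibitem{Mi} A.~E.~Mironov. \emph{New examples of Hamilton-minimal
and minimal Lagrangian manifolds in $\C^n$ and $\CP^n$}. Sb.
Math.~195 (2004), 85--96.

\bibitem{MP} A.~E.~Mironov and T.~E.~Panov. \emph{Intersections of
quadrics, moment-angle manifolds, and Hamiltonian-minimal Lagrangian
embeddings}. Funct. Anal. Appl.~47 (2013), 38--49.

\bibitem{Mo} R.~Montgomery. \emph{Isoholonomic problems and some
applications}. Comm. Math. Phys.~128 (1990), 565--592.

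\bibitem{Oh90} Y.-G.~Oh. \emph{Second variation and stabilities of
minimal Lagrangian submanifolds in K\"ahler manifolds}. Invent.
Math.~101 (1990), 501--519.

\bibitem{Oh93} Y.-G.~Oh. \emph{Volume minimization of Lagrangian
submanifolds under Hamiltonian deformations}. Math.~Z.~212 (1993),
175--192.

\bibitem{Vi} C.~Viterbo. \emph{Metric and isoperimetric problems in
symplectic geometry}. J.~Amer. Math. Soc.~13 (2000), 411--431.

\end{thebibliography}

\end{document}
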